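\documentclass[reqno]{amsart}
\usepackage[letterpaper, hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\iu}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

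\title[Return Probability in the Delocalized Phase]{Return Probability in the Delocalized Phase of the Anderson Model on the Bethe Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the long-time decay of the return probability in the delocalized phase of the Anderson model on the Bethe lattice. For every degree $d\ge3$ and Gaussian disorder of any strength, its logarithm is of exact order $-\sqrt{\ln t}\,\exp\sqrt{2\ln(d-1)\ln t}$. The decay is thus faster than every power of $t$ and slower than every stretched exponential. The same law holds on random regular graphs with $N$ vertices up to times of order $\ln N$. For uniform disorder above an explicit strength, the decay lies between two stretched exponentials. We also show that the spectral density of a typical sample is smooth and positive throughout the delocalized phase. The proof develops a lower-tail bootstrap for the resolvent (Liu--Lopatto, 2026) into a sharp estimate, and combines it with a contraction property of the tree recursion at real energies.
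\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A quantum particle in a random potential may stay near its initial position forever, or it may escape to infinity. This is the distinction between localized and delocalized states introduced by Anderson \cite{And58}. The most direct observable that separates the two cases is the \emph{return probability}, the chance of finding the particle at its starting point at time $t$. It tends to zero for states in the absolutely continuous spectrum, but the spectral type says nothing about the rate.

The Bethe lattice, or infinite $d$-regular tree, is the classical setting in which both phases can be studied \cite{AAT73}. Absolutely continuous spectrum at weak disorder was established by Klein \cite{Kle98}, with other proofs in \cite{ASW06,FHS07,JL26}. Aizenman and Warzel found a criterion for it that is not perturbative \cite{AW13}, and Drogin and Smart described nearly the whole spectrum at weak disorder \cite{DS25}. For large $d$, Aggarwal and Lopatto located the mobility edges \cite{AL25}. Liu and Lopatto transferred that phase diagram to random regular graphs \cite{LL26}.

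The return probability on these graphs has been debated in the physics literature, where it serves as a model for relaxation near a many-body localization transition. Three behaviors have been proposed for the delocalized phase. Biroli and Tarzia reported power laws over long time windows \cite{BT17} (see also \cite{KAI18}). Bera, De Tomasi, Khaymovich, and Scardicchio gave numerical evidence for a stretched exponential when the disorder is uniform and moderately strong \cite{BDKS18}. Tikhonov and Mirlin predicted a crossover to exponential decay \cite{TM19}.

Rigorous information is much weaker. Time-averaged ballistic spreading was proved at weak disorder in \cite{Kle96}, and in the presence of absolutely continuous spectrum in \cite{AW12}. This concerns the part of the wave packet that escapes, and gives no rate for the part that remains. The second moment bound on the resolvent in \cite{Kle98} implies, by Plancherel's theorem, that the return probability is integrable in time at weak disorder. Convergence to zero without a rate is stated in \cite{DS25}. We are not aware of any earlier proof of superpolynomial decay in the delocalized phase, or of a lower bound there that excludes exponential decay.

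In this article, we determine the decay for Gaussian disorder, at every degree and disorder strength and in the whole delocalized phase. It follows none of the three proposed laws. For uniform disorder, we confirm the stretched exponential form seen in \cite{BDKS18}.

\subsection{Main Results}
Fix $d\ge3$ and set $K=d-1$. Let $\bbT$ be the $d$-regular tree with root $0$, and let $A$ be its adjacency operator. Let $V$ be a diagonal operator with independent entries $V_x$ of density $\rho$. Throughout the paper, we assume that $\rho$ is bounded and has finite moments of all orders. We set
\[
H=-A+V,\qquad R(z)=(H-z)^{-1},
\]
and let $\mu_0$ be the spectral measure of $H$ at $\delta_0$.

\begin{definition}
The \emph{delocalized phase} $\cD$ is the set of $E\in\R$ such that $\Im R_{00}(E+\iu\eta)$ does not tend to zero in probability as $\eta\downarrow0$.
\end{definition}

By Fubini's theorem, the absolutely continuous part of $\mu_0$ is almost surely carried by $\cD$. In the Gaussian large-degree regime of \cite[Theorem 2.1]{LL26}, the set $\cD$ contains the open interval between the two mobility edges, after a rescaling of the energy.

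To keep localized states out of the wave packet, we apply an energy filter. It must be regular enough not to create a slow tail of its own.

\begin{definition}
A \emph{cutoff} is a nonzero smooth function $f\colon\R\to\C$ with compact support in $\cD$ such that, for some $s>1$ and $C_f\ge1$,
\begin{equation}\label{e:gevrey}
\|f^{(k)}\|_\infty\le C_f^{k+1}k^{sk}\qquad\text{for all }k\ge0.
\end{equation}
The \emph{return amplitude} and \emph{return probability} are
\[
\alpha_f(t)=\langle\delta_0,f(H)e^{-\iu tH}\delta_0\rangle,\qquad P_f(t)=\E\big[|\alpha_f(t)|^2\big].
\]
We define $P_{f,N}(t)$ in the same way for the Anderson model on a uniformly random $d$-regular graph with $N$ vertices, with a fixed vertex in place of the root. In that case the expectation also averages over the graph.
\end{definition}

Condition \eqref{e:gevrey} defines a Gevrey class, and such classes contain bump functions on every interval. We now state our main theorem. For $t>1$, set
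\[
\Psi(t)=\sqrt{\ln t}\,\exp\big(\sqrt{2\ln K\,\ln t}\big).
\]
This function grows faster than every power of $\ln t$ and slower than every power of $t$.

\begin{theorem}\label{t:gauss}
Let $d\ge3$, let $\rho$ be a centered Gaussian density of any variance, and let $f$ be a cutoff. There exist $c,C,t_0>0$ such that
\begin{equation}\label{e:main}
e^{-C\Psi(t)}\le P_f(t)\le e^{-c\Psi(t)}\qquad\text{for all }t\ge t_0.
\end{equation}
The same bounds hold for $P_{f,N}(t)$ whenever $t_0\le t\le c\ln N$. Moreover, almost surely $|\alpha_f(t)|\le e^{-c\Psi(t)}$ for all sufficiently large $t$.
\end{theorem}

Our second theorem treats other disorder distributions.

\begin{theorem}\label{t:general}
Let $d\ge3$, and let $\rho$ be a bounded density with finite moments of all orders. Then $\cD$ is open, and the following claims hold.
\begin{enumerate}
\item For every cutoff $f$ and every $k$, we have $P_f(t)=O(t^{-k})$ as $t\to\infty$. Almost surely, the restriction of $\mu_0$ to $\cD$ has a strictly positive $C^\infty$ density.
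\item Suppose that $\rho$ has compact support. For every cutoff $f$, there exists $\gamma>0$ such that $P_f(t)\le\exp(-t^\gamma)$ for all large $t$.
\item Suppose that $\rho$ is uniform on $[-W/2,W/2]$ with $W>2K+4$. Let $f$ be a cutoff whose modulus attains its maximum at a point of $[2-W/2,W/2-2]$. There exists $C>0$ such that, for all large $t$,
\[
P_f(t)\ge\exp(-Ct^{\gamma_K}),\qquad \gamma_K=\frac{\ln K}{2\ln(K+1)-\ln K}<1.
\]
\end{enumerate}
\end{theorem}

For $d=3$, the condition in the last part reads $W>8$, while numerical studies place the transition at the band center near $W=18$ (see \cite{KAI18,TM19}). The exponent $\gamma_K$ does not depend on $f$, so the slow decay is not produced by the filter. We do not identify the exact stretching exponent in this case, nor the best constants in \eqref{e:main}.

\subsection{Proof Ideas}
A small imaginary part of the resolvent signals a region from which escape is slow. The key step of \cite[Section 7]{LL26} bounds the probability of this event: if the imaginary part is of order one with some fixed probability, then branching upgrades this to a polynomial bound on its lower tail. An earlier recursive estimate of this kind appears in \cite{AW12}. In \cite{LL26}, the bootstrap yields the exponent $31/301$, which suffices for a second moment bound when $d\ge10$. We run it on all negative moments, using an inequality that involves two generations of the tree. For Gaussian disorder, this gives the tail $\exp(-c\Psi(1/\eps))$.

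To convert the tail bound into decay in time, we cut the tree at depth $L$ and impose an absorbing boundary condition. If all imaginary parts in the truncated tree are at least $\eps$, its resolvent continues analytically to a distance of order $\eps/L$ below the real axis. The truncation error is exponentially small in $L$, even at real energies, and proving this is the main additional step. We use the hyperbolic distance and its convexity, as in \cite{FHS07,DS25}, and we gain from relative phases, as in \cite{KLW12}. Those arguments compare the resolvent with a nonrandom one and require weak disorder. We instead compare it with a random stationary solution, in a weighted norm adapted to the current carried by that solution. The weight is analogous to the invariant density for harmonic flow on Galton--Watson trees in \cite{LPP95}. Taking $L$ of order $\Psi(t)$ balances the errors.

The lower bounds come from rare configurations that trap the particle, a mechanism familiar from the physics of nearly localized states in metals \cite{MK95}. For Gaussian disorder, we use a barrier whose height decreases by a factor $\sqrt K$ in each generation. Every generation then has the same probabilistic cost. A barrier of $r$ generations has probability $\exp(-O(rK^r))$ and holds the particle for a time of about $K^{r^2/2}$, which explains the form of $\Psi$.

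\section{Proof Outline}\label{s:outline}

\subsection{Notation and Conventions}
Let $\bbH=\{z\in\C:\Im z>0\}$, and let $\overline\bbH$ be its closure. The letters $c$ and $C$ denote positive constants that may change between appearances. For a vertex $x$, we write $|x|$ for its depth and $\ch(x)$ for its set of children.

For $x\ne0$ and $z\in\bbH$, let $\Gamma_x(z)$ be the resolvent entry at $x$ of the restriction of $H$ to $x$ and its descendants. The Schur complement formula gives
\begin{equation}\label{e:rec}
\Gamma_x(z)=\frac1{V_x-z-\sum_{v\in\ch(x)}\Gamma_v(z)},\qquad
R_{00}(z)=\frac1{V_0-z-\sum_{v\in\ch(0)}\Gamma_v(z)}.
\end{equation}
For $z\in\overline\bbH$, we define truncated versions of these quantities by $b^{(0)}_x(z)=\iu$ and
\begin{equation}\label{e:trunc}
b_x^{(h+1)}(z)=\frac1{V_x-z-\sum_{v\in\ch(x)}b^{(h)}_v(z)},\qquad
R^{(h+1)}(z)=\frac1{V_0-z-\sum_{v\in\ch(0)}b_v^{(h)}(z)}.
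\end{equation}
They are rational functions of $z$ that map $\overline\bbH$ into $\bbH$.

Given $E\in\R$ and a probability measure $\nu$ on $\overline\bbH$, let $T_E\nu$ be the law of $(V-E-\sum_{j=1}^Kb_j)^{-1}$. Here $V$ has density $\rho$, the $b_j$ have law $\nu$, and all are independent. For every complex random variable $\xi$ independent of $V$, we have
\begin{equation}\label{e:weak}
\P\big(|V-\xi|^{-1}>u\big)\le2\|\rho\|_\infty/u\qquad\text{for all }u>0.
\end{equation}

\subsection{Upper Bounds}
For a compact set $I\subset\cD$, define
\[
p_I(\eps)=\sup_{E\in I}\,\sup_{h\ge0}\,\P\big(\Im b_x^{(h)}(E)<\eps\big).
\]
The following lemma contains our estimates on the resolvent. It is proved in Section~\ref{s:contraction}, using the bootstrap of Section~\ref{s:bootstrap}.

\begin{lemma}\label{l:resolvent}
The set $\cD$ is open. For every compact $I\subset\cD$, there exist $c,C>0$ such that the following hold.
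\begin{enumerate}
\item For all $E\in I$, $L\ge1$, and $\eta\in(0,c)$,
\[
\E\big|R_{00}(E+\iu\eta)-R^{(L)}(E)\big|\le C\big(e^{-cL}+\eta^{1/4}\big).
\]
\item For every $\lambda>0$, we have $p_I(\eps)=O(\eps^\lambda)$ as $\eps\downarrow0$. For $\eps<c$, we have $p_I(\eps)\le\exp(-\eps^{-c})$ if $\rho$ has compact support, and $p_I(\eps)\le\exp(-c\Psi(1/\eps))$ if $\rho$ is Gaussian.
\item For every $E\in I$, the variable $R_{00}(E+\iu\eta)$ converges in $L^1$ as $\eta\downarrow0$. Its limit $\widetilde R$ satisfies $\E[(\Im\widetilde R)^{-1}]\le C$.
\end{enumerate}
\end{lemma}

The next lemma bounds the return amplitude in terms of $p_I$. Its proof is in Section~\ref{s:continuation}.

\begin{lemma}\label{l:amplitude}
Let $f$ be a cutoff satisfying \eqref{e:gevrey}, and set $I=\supp f$. There exist $C_0\ge1$ and $c,C>0$ such that the following holds. If $t\ge1$, $L\ge1$ is an integer, and $\eps=C_0L^{s+1}/t\le1$, then
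\begin{equation}\label{e:amplitude}
\E|\alpha_f(t)|\le Ct\big(e^{-cL}+K^Lp_I(\eps)\big).
\end{equation}
\end{lemma}

\subsection{Lower Bounds and Finite Graphs}
The lower bounds are proved in Section~\ref{s:traps}.

\begin{lemma}\label{l:lower}
In the setting of Theorem~\ref{t:gauss}, we have $P_f(t)\ge e^{-C\Psi(t)}$ for large $t$. In the setting of Theorem~\ref{t:general}(3), we have $P_f(t)\ge\exp(-Ct^{\gamma_K})$ for large $t$.
\end{lemma}

We pass to random regular graphs with the following comparison, shown in Appendix~\ref{s:rrg}.

\begin{lemma}\label{l:rrg}
Let $f$ be a cutoff satisfying \eqref{e:gevrey}. There exist $c,C>0$ such that, for $0\le t\le c\ln N$,
\[
|P_{f,N}(t)-P_f(t)|\le C\exp\big(-c(\ln N)^{1/s}\big).
\]
\end{lemma}

\subsection{Proof of Main Results}
Since $|\alpha_f|\le\|f\|_\infty$, we have $P_f(t)\le\|f\|_\infty\E|\alpha_f(t)|$.

\begin{proof}[Proof of Theorem~\ref{t:gauss}]
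Apply Lemma~\ref{l:amplitude} with $L=\lfloor c_0\Psi(t)\rfloor$, where $c_0\in(0,1)$. Since $\ln\Psi(t)=O(\sqrt{\ln t})$, we have $\ln(1/\eps)\ge\ln t-C\sqrt{\ln t}$ for large $t$, with $C$ independent of $c_0$. Hence $\sqrt{\ln(1/\eps)}\ge\sqrt{\ln t}-C$, and Lemma~\ref{l:resolvent} gives $p_I(\eps)\le e^{-c_1\Psi(t)}$ with $c_1$ independent of $c_0$. Choose $c_0$ so that $c_0\ln K\le c_1/2$. The factor $t$ in \eqref{e:amplitude} is negligible because $\Psi(t)/\ln t\to\infty$, and the upper bound in \eqref{e:main} follows. The lower bound is Lemma~\ref{l:lower}.

For $t\le\ln N$, we have $\Psi(t)\le(\ln N)^{o(1)}$. The error in Lemma~\ref{l:rrg} is therefore smaller than half of the lower bound in \eqref{e:main} when $N$ is large. This proves the claim about $P_{f,N}$, after adjusting the constants.

Finally, \eqref{e:main} shows that $\int_2^\infty|\alpha_f(t)|^2e^{c\Psi(t)/2}\,dt$ is almost surely finite. The function $\alpha_f$ is Lipschitz with a deterministic constant, since $f$ has compact support. Thus $\int_t^\infty|\alpha_f|^2\ge c'|\alpha_f(t)|^3$. It follows that $|\alpha_f(t)|^3e^{c\Psi(t)/2}$ is almost surely bounded, which gives the last claim.
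\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Openness is part of Lemma~\ref{l:resolvent}, and part (3) is Lemma~\ref{l:lower}.

For part (1), take $L=\lceil M\ln t\rceil$ in \eqref{e:amplitude}. Then $\eps\le t^{-1/2}$ for large $t$, so
\[
\E|\alpha_f(t)|=O\big(t^{1-cM}+t^{1+M\ln K-\lambda/2}\big)
\]
for all $M$ and $\lambda$. Choosing first $M$ and then $\lambda$ large gives decay faster than every power. For real $f$, we have $|\alpha_f(-t)|=|\alpha_f(t)|$, so almost surely $\int|t|^k|\alpha_f(t)|\,dt<\infty$ for all $k$. Since $\alpha_f$ is the Fourier transform of $f\mu_0$, this measure has a smooth density. Using countably many cutoffs, we conclude that $\mu_0$ has a smooth density $n$ on $\cD$.

For each $E\in\cD$, we have $\pi n(E)=\lim_{\eta\downarrow0}\Im R_{00}(E+\iu\eta)$. By Lemma~\ref{l:resolvent}(3) and Fubini's theorem, $1/n$ is almost surely locally integrable on $\cD$. A nonnegative $C^1$ function with this property has no zeros.

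For part (2), take $L=\lceil t^\beta\rceil$ with $\beta(s+1)<1/2$. Then $p_I(\eps)\le\exp(-t^{c/2})$ for large $t$. If also $\beta<c/2$, then \eqref{e:amplitude} gives the claim with $\gamma=\beta/2$.
\end{proof}

\section{Lower Tail of the Imaginary Part}\label{s:bootstrap}

\subsection{Preliminaries}
For $b\in\overline\bbH$ and $\theta\in(0,1/4)$, set
\[
Y(b)=\frac{\Im b}{|b+\iu|^2},\qquad \cK_\theta=\{b:Y(b)\ge\theta\}.
\]
We have
\begin{equation}\label{e:Y}
Y(b)\le\Im b,\qquad |b|\le Y(b)^{-1},\qquad Y(b)\le Y(\iu)=1/4.
\end{equation}
The sets $\cK_\theta$ are compact subsets of $\bbH$, and every compact subset of $\bbH$ lies in one of them. If $X=V-E-\sum_jb_j$ with $V$ and $E$ real, then
\begin{equation}\label{e:Yrec}
Y(1/X)=\frac{\sum_j\Im b_j}{|X-\iu|^2}.
\end{equation}

\begin{definition}
A family $\cF$ of probability measures on $\overline\bbH$ is \emph{$\theta$-seeded at $E$} if every member gives mass at least $\theta$ to $\cK_\theta$, and every member is either $\delta_\iu$ or $T_E\nu$ for some $\nu\in\cF$.
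\end{definition}

In this section we fix such a family. Constants may depend on $\rho$, $K$, $\theta$, and an upper bound for $|E|$, but not otherwise on $\cF$ or $E$. We define
\[
F(\eps)=\sup_{\nu\in\cF}\nu(Y\le\eps),\qquad M(\lambda)=\sup_{\nu\in\cF}\int Y^{-\lambda}\,d\nu.
\]
The first lemma follows the argument of \cite[Section 7]{LL26}.

\begin{lemma}\label{l:first}
There exist $\lambda_0,C>0$ such that $M(\lambda_0)\le C$.
\end{lemma}

\begin{proof}
Let $\eps<\theta$. The measure $\delta_\iu$ does not contribute to $F(\eps^{3/2})$, so consider a member $T_E\nu$ and represent it as the law of $1/X$. By \eqref{e:Y} and \eqref{e:Yrec}, the event $Y(1/X)\le\eps^{3/2}$ implies that $|X-\iu|\ge\eps^{-1/4}$ or that $Y(b_j)\le\eps$ for all $j$. By \eqref{e:weak}, the first alternative has probability at most $C_1\eps^{1/4}$, where we may take $C_1\ge1$. Since $K\ge2$, we obtain
\[
F(\eps^{3/2})\le F(\eps)^2+C_1\eps^{1/4}.
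\]
Set $q=1-\theta$, and choose $\eps_0<\theta$ such that $C_1\eps_0^{1/4}q^{-3/2}\le1-q^{1/2}$. We claim that $F(\eps_0^u)\le q^u$ for $u=(3/2)^k$ and all $k\ge0$. This holds for $k=0$ by hypothesis. If it holds for $u$, then
\[
F(\eps_0^{3u/2})\le q^{3u/2}\Big(q^{u/2}+C_1\big(\eps_0^{1/4}q^{-3/2}\big)^u\Big)\le q^{3u/2}.
\]
By monotonicity, $F(\eps)\le\eps^{2\beta/3}$ for all $\eps\le\eps_0$, where $\beta=\ln q/\ln\eps_0$. We may take $\lambda_0=\beta/3$.
\end{proof}

\subsection{Bootstrap and Conclusion}
The preceding proof loses accuracy when $X$ is large because some $b_j$ is large. In that case $\Im b_j$ is amplified as well, and the two effects cancel. The next lemma uses this cancellation.

\begin{lemma}\label{l:moments}
There exists $C>0$ such that, for all $\lambda>0$,
\[
M(\lambda)\le(K+1)\,C^\lambda\,\E\big[(1+V^2)^\lambda\big]\,M(\lambda/K)^K.
\]
\end{lemma}

\begin{proof}
The bound is clear for the member $\delta_\iu$, since $M\ge1$. For a member $T_E\nu$, keep the notation of \eqref{e:Yrec} and set $B=\max\{1,|b_1|^2,\dots,|b_K|^2\}$. Then $|X-\iu|^2\le C(1+V^2)B$. If $B=1$, which is always the case when $\nu=\delta_\iu$, we get
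\[
Y(1/X)\ge\frac{c}{1+V^2}\sum_{k=1}^KY(b_k).
\]
If $\nu=T_E\nu'$, write $b_j=(V_j-E-\sum_kb_{jk})^{-1}$ with independent $b_{jk}$ of law $\nu'$. Then $\Im b_j=|b_j|^2\sum_k\Im b_{jk}$. On the event $B=|b_j|^2$, this gives
\[
Y(1/X)\ge\frac c{1+V^2}\sum_{k=1}^KY(b_{jk}).
\]
Each of these sums is at least the geometric mean of its terms. Therefore
\[
Y(1/X)^{-\lambda}\le C^\lambda(1+V^2)^\lambda\Big(\prod_{k}Y(b_k)^{-\lambda/K}+\sum_{j}\prod_{k}Y(b_{jk})^{-\lambda/K}\Big),
\]
where the sum over $j$ is omitted if $\nu=\delta_\iu$. The factors in each product are independent of each other and of $V$, so the claim follows by taking expectations.
\end{proof}

\begin{proposition}\label{p:tail}
For every $\lambda>0$, we have $M(\lambda)\le C_\lambda$. There exists $c>0$ such that, for $\eps<c$, we have $F(\eps)\le\exp(-\eps^{-c})$ if $\rho$ has compact support, and $F(\eps)\le\exp(-c\Psi(1/\eps))$ if $\rho$ is Gaussian.
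\end{proposition}

\begin{proof}
Set $\lambda_k=\lambda_0K^k$ and $\ell_k=\lambda_k^{-1}\ln M(\lambda_k)$. Lemmas~\ref{l:first} and~\ref{l:moments} give $\ell_0\le C$ and
\[
\ell_k\le\ell_{k-1}+\lambda_k^{-1}\ln\E\big[(1+V^2)^{\lambda_k}\big]+C.
\]
This proves the first claim. By Markov's inequality,
\begin{equation}\label{e:markov}
F(e^{-u})\le\exp\big(-\lambda_k(u-\ell_k)\big).
\end{equation}
If $\rho$ has compact support, then $\ell_k\le C(k+1)$, and we take $k=\lfloor u/(2C)\rfloor-1$ in \eqref{e:markov}.

If $\rho$ is Gaussian, then $\E[(1+V^2)^\lambda]\le(C(1+\lambda))^\lambda$. Hence
\[
\ell_k\le\tfrac12k^2\ln K+C(k+1).
\]
Take $k=\lfloor\sqrt{2u/\ln K}\rfloor-k_0$, where $k_0$ is a large constant. For large $u$, we then have $u-\ell_k\ge k$ and $k\lambda_k\ge c\sqrt u\,e^{\sqrt{2u\ln K}}=c\Psi(e^u)$.
\end{proof}

\section{Contraction at Real Energies}\label{s:contraction}

In this section, we prove Lemma~\ref{l:resolvent}.

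\subsection{Hyperbolic Distance}
For $a,b\in\bbH$, set
\[
Q(a,b)=\frac{|a-b|^2}{\Im a\,\Im b}.
\]
The hyperbolic distance satisfies $\cosh\dist(a,b)=1+Q(a,b)/2$. In particular, $Q$ is invariant under the maps $u\mapsto(v-u)^{-1}$ with $v\in\R$. The ratios $\Im a/\Im b$ and $\Im b/\Im a$ are at most $2+Q(a,b)$. It follows that
\begin{equation}\label{e:euclid}
|a-b|\le\Im a\,\sqrt{Q(a,b)(2+Q(a,b))},
\end{equation}
and that, for $\delta\in\overline\bbH$,
\begin{equation}\label{e:shift}
\sqrt{Q(a,b+\delta)}\le\sqrt{Q(a,b)}+\frac{|\delta|}{\Im a}\sqrt{2+Q(a,b)}.
\end{equation}

Given finitely many pairs $a_j,b_j\in\bbH$, write
\[
S_a=\sum_ja_j,\qquad S_b=\sum_jb_j,\qquad Q_j=Q(a_j,b_j),\qquad p_j=\frac{\Im a_j}{\Im S_a},\qquad\zeta_j=\frac{a_j-b_j}{\Im b_j}.
\]
Let $\zeta_*=(S_a-S_b)/\Im S_b$, which is the mean of the $\zeta_j$ with weights $\Im b_j$. Since $|\zeta_j|^2\Im b_j=Q_j\Im a_j$, expanding the square gives
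\begin{equation}\label{e:convex}
\sum_jp_jQ_j-Q(S_a,S_b)=\frac1{\Im S_a}\sum_j|\zeta_j-\zeta_*|^2\,\Im b_j\ge0.
\end{equation}

\subsection{The Stationary Solution and Its Weight}
Fix $E\in\R$ and a measure $\nu$ such that $T_E\nu=\nu$ and $\nu(\cK_\theta)\ge\theta$. Until Section~\ref{s:conclusion}, constants depend only on $\rho$, $K$, $\theta$, and an upper bound for $|E|$. The family $\{\nu\}$ is $\theta$-seeded. By Proposition~\ref{p:tail} and \eqref{e:Y}, all moments of $|a|$, $1/\Im a$, and $1/Y(a)$ under $\nu$ are bounded by constants.

Place independent variables of law $\nu$ at depth $n$, and define $a_x$ at smaller depths by
\[
a_x=\frac1{V_x-U_x},\qquad U_x=E+\sum_{v\in\ch(x)}a_v.
\]
These constructions are consistent in $n$. By Kolmogorov's theorem, they define a field $(a_x)_{x\ne0}$ jointly with the potential. We call the values of $V$ and $a$ at $x$ and its descendants the \emph{data of $x$}. The data of the vertices at a given depth are independent and identically distributed, and independent of the potential at smaller depths.

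Fix $x\ne0$ and label its children by $1,\dots,K$. For $a\in\bbH$, define
\[
w(a)=\int\frac{\Im a'}{|1-aa'|^2}\,\nu(da'),\qquad m(a)=w(a)\Im a.
\]

\begin{lemma}\label{l:weight}
For all $a\in\bbH$, we have $c\le|a+\iu|^2w(a)\le C$ and
\begin{equation}\label{e:eigen}
w(a)=K\,\E\big[|a_x|^2w(a_x)\,\big|\,a_1=a\big].
\end{equation}
\end{lemma}

\begin{proof}
The lower bound follows by restricting the integral to $\cK_\theta$. Next, write $a'=1/X$ with $X=V_x-U_x$, and set $S=\sum_j\Im a_j$. Then
\[
w(a)=\E\frac S{|X-a|^2}=K\,\E\frac{\Im a_1}{|X-a|^2}.
\]
Since $|X-a|\ge S$, we have $|a+\iu|/|X-a|\le1+|X+\iu|/S$. The moment bounds now give the upper bound. For \eqref{e:eigen}, set $\hat a=(V_x-E-a-\sum_{j\ge2}a_j)^{-1}$. Then $|X-a|^{-2}=|\hat a|^2|1-\hat aa_1|^{-2}$. Integrating first over $a_1$ gives $w(a)=K\,\E[|\hat a|^2w(\hat a)]$.
\end{proof}

In particular, $cY\le m\le C$. By \eqref{e:eigen}, weighting the law of $(V_x,a_2,\dots,a_K)$ by $K|a_x|^2w(a_x)/w(a)$, with $a_1=a$ held fixed, produces a probability measure. We denote it by $\mathsf P_a$, and its expectation by $\mathsf E_a$. Observe that
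\[
m(a_x)p_j=|a_x|^2w(a_x)\Im a_j.
\]
Let $\chi\ge0$ be a function of $(V_x,a_1,\dots,a_K)$ that is symmetric in the $a_j$, and let $g_j\ge0$ be a fixed function of the data of $j$. Conditioning on the data of one child gives
\begin{equation}\label{e:transport}
\E\Big[m(a_x)\,\chi\sum_jp_jg_j\Big]=\E\big[m(a_1)\,g_1\,\mathsf E_{a_1}[\chi]\big].
\end{equation}

\subsection{Contraction Estimate}
Fix $z\in\overline\bbH$ such that $\delta=z-E$ satisfies $|\delta|\le1$. We compare $a_x$ with one of two fields. Either $b_x^{(h)}=b_x^{(h)}(z)$, or $z\in\bbH$ and $b_x^{(h)}=\Gamma_x(z)$ for all $h$. In both cases, the first recursion in \eqref{e:trunc} holds. Set
\[
Q_x^{(h)}=Q(a_x,b_x^{(h)}),\qquad\Phi_h=\E\big[m(a_x)(Q_x^{(h)})^2\big].
\]
We have $Q(a,b)\le4/(Y(a)Y(b))$, so $\Phi_0\le C$ in the first case. In the second case, $\Phi_0$ is finite because $Y(\Gamma_x(z))\ge c_z/(1+V_x^2)$ for some $c_z>0$.

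We apply the notation of \eqref{e:convex} to the pairs $(a_j,b_j^{(h)})$ at the children of $x$, and define
\[
\Delta_h=\sum_jp_jQ_j^2-Q(S_a,S_b)^2.
\]
By \eqref{e:convex} and Jensen's inequality, $\Delta_h\ge0$.

\begin{lemma}\label{l:onestep}
Let $\chi$ be as in \eqref{e:transport}, with $\chi\le1$. Then
\[
\E\big[m(a_x)\chi\,(Q_x^{(h+1)})^2\big]\le\E\big[m(a_1)(Q_1^{(h)})^2\,\mathsf E_{a_1}[\chi]\big]-\E\big[m(a_x)\chi\Delta_h\big]+e_h,
\]
where $e_h=C|\delta|(1+\Phi_h)$. In particular, $\Phi_{h+1}\le\Phi_h+e_h$, and every $\Phi_h$ is finite.
\end{lemma}

\begin{proof}
By invariance, $Q_x^{(h+1)}=Q(S_a,S_b+\delta)$. Set $\kappa=|\delta|/\Im S_a$. Raising \eqref{e:shift} to the fourth power gives
\[
(Q_x^{(h+1)})^2\le\sum_jp_jQ_j^2-\Delta_h+C(\kappa+\kappa^4)\sum_jp_j(1+Q_j^2).
\]
By \eqref{e:transport}, it suffices to show that $\mathsf E_a[\kappa+\kappa^4]\le C|\delta|$ for all $a$. Put $\xi=V_x-E-\sum_{j\ge2}a_j$, so that $a_x=(\xi-a)^{-1}$. By Lemma~\ref{l:weight} and the bound $|\xi-a-\iu|\ge1$, the density defining $\mathsf P_a$ is at most
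\[
\frac{C|a+\iu|^2}{|\xi-a-\iu|^2}\le C(1+|\xi|)^2.
\]
Since $\kappa\le|\delta|/\Im a_2$, the moment bounds complete the proof.
\end{proof}

Call a vertex $x$ \emph{regular} if $\Im U_x\ge\theta$ and $|U_x-E|\le K/\theta$. This holds if all its children have values in $\cK_\theta$, so it has probability at least $\theta^K$. Fix $v_0$ such that $\P(|V|\le v_0)\ge3/4$, and define
\[
G_h=\E\big[m(a_x)(Q_x^{(h)})^2\one\{x\text{ is regular}\}\big].
\]
The next lemma shows that a fixed fraction of $G_h$ is lost in one step.

\begin{lemma}\label{l:gain}
There exists $c_1\in(0,1)$ such that $\E[m(a_x)\Delta_h]\ge c_1G_h$ for all $h\ge1$.
\end{lemma}

\begin{proof}
Abbreviate $b_j=b_j^{(h)}$. Since $h\ge1$, we have $b_j=(V_j-U_j')^{-1}$, where $U_j'\in\bbH$ does not depend on $V_j$. Hence $Q_j=Q(U_j,U_j')$ does not depend on $V_j$ either. Set $\omega_j=(b_j-a_j)/(b_j-\overline{a_j})$. Direct computation gives
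\[
\omega_j=\frac{U_j'-U_j}{U_j'-\overline{U_j}}\cdot\frac{\overline{U_j}-V_j}{U_j-V_j},\qquad
\zeta_j=-2\iu\,\frac{\omega_j-|\omega_j|^2}{1-|\omega_j|^2}.
\]
As $V_j$ varies, $|\omega_j|$ stays constant. So $\zeta_j$ moves on a fixed circle of radius $r_j=2|\omega_j|/(1-|\omega_j|^2)$, and $|\zeta_j|\le2r_j$. Its angular position is a constant minus $2\arg(U_j-V_j)$. This angle is monotone in $V_j$ and makes at most one turn. If $j$ is regular and $|V_j|\le v_0$, its derivative has modulus at least $c$. Since $\rho$ is bounded, for regular $j$ and all $\zeta\in\C$ and $\tau>0$ we get
\[
\P\big(|V_j|\le v_0,\ |\zeta_j-\zeta|<\tau r_j\,\big|\,U_j,U_j'\big)\le C\tau.
\]
Condition on the data of the children of $1$ and $2$, and suppose that $1$ and $2$ are regular. Apply the last bound to the index $j\in\{1,2\}$ with the larger radius, taking $\tau$ to be a small constant. With conditional probability at least $1/4$, we then have
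\begin{equation}\label{e:separate}
|V_1|,|V_2|\le v_0,\qquad|\zeta_1-\zeta_2|\ge c\max\{|\zeta_1|,|\zeta_2|\}.
\end{equation}

Let $\Omega$ be the event that $1$ and $2$ are regular, \eqref{e:separate} holds, $|V_x|\le v_0$, and $a_j\in\cK_\theta$ for $j\ge3$. Given the data of the children of $1$, it has probability at least $c$ whenever $1$ is regular. On $\Omega$, every $a_j$ lies in a fixed compact subset of $\bbH$. Hence $p_1$, $p_2$, and $m(a_x)$ are at least $c$. Writing $\overline Q=\sum_jp_jQ_j$, we obtain from \eqref{e:convex} and \eqref{e:separate} that
\[
\overline Q-Q(S_a,S_b)\ge\frac{\min\{\Im b_1,\Im b_2\}}{2\Im S_a}|\zeta_1-\zeta_2|^2
\ge c\min_{j=1,2}\frac{|\zeta_j|^2\Im b_j}{\Im S_a}\ge c\min\{Q_1,Q_2\}.
\]
Therefore, on $\Omega$,
\[
\Delta_h=\Big(\sum_jp_jQ_j^2-\overline Q^2\Big)+\Big(\overline Q^2-Q(S_a,S_b)^2\Big)
\ge p_1p_2(Q_1-Q_2)^2+c\min\{Q_1,Q_2\}^2\ge cQ_1^2.
\]
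Since $Q_1$ is determined by the data of the children of $1$, this gives
\[
\E[m(a_x)\Delta_h]\ge c\,\E\big[Q_1^2\one\{1\text{ is regular}\}\big].
\]
The claim follows because $m\le C$.
\end{proof}

It remains to exclude that $\Phi_h$ concentrates on vertices that are not regular.

\begin{lemma}\label{l:mixing}
There exists $c_2\in(0,1)$ such that $\Phi_h-G_h\le(1-c_2)\Phi_{h-2}+e_{h-1}+e_{h-2}$ for all $h\ge2$.
\end{lemma}

\begin{proof}
Consider the event that $|V_x|\le v_0$ and $a_2,\dots,a_K\in\cK_\theta$. On it, we have $c/|a_1+\iu|\le|a_x|\le1/\theta$. By Lemma~\ref{l:weight}, its $\mathsf P_a$-probability is at least some $c'\in(0,1)$, uniformly in $a$. If also $|a_1|\le1/\theta$, then $x$ is regular on this event. Thus
\[
\mathsf P_a(x\text{ is not regular})\le1-c'\one\{|a|\le1/\theta\},\qquad\mathsf P_a(|a_x|\le1/\theta)\ge c'.
\]
Two applications of Lemma~\ref{l:onestep} now give
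\begin{align*}
\Phi_h-G_h&\le\E\big[m(a_x)(Q_x^{(h-1)})^2\big(1-c'\one\{|a_x|\le1/\theta\}\big)\big]+e_{h-1}\\
&\le(1-(c')^2)\Phi_{h-2}+e_{h-2}+e_{h-1}.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{p:contraction}
There exist $\delta_0,c,C>0$ such that, if $z\in\overline\bbH$ and $|z-E|\le\delta_0$, then for all $h\ge0$,
\begin{equation}\label{e:contract}
\E\big[Q(a_x,b_x^{(h)}(z))^{3/2}\big]\le C\big(e^{-ch}+|z-E|\big)^{3/4}.
\end{equation}
If moreover $z\in\bbH$, then $\E[Q(a_x,\Gamma_x(z))^{3/2}]\le C|z-E|^{3/4}$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{l:onestep}, \ref{l:gain}, and~\ref{l:mixing}, for $h\ge2$ we have
\begin{align*}
\Phi_{h+1}&\le(1-c_1)\Phi_h+c_1(\Phi_h-G_h)+e_h\\
&\le(1-c_1c_2)\Phi_{h-2}+C|\delta|(1+\Phi_{h-2}).
\end{align*}
In the second line, we used $\Phi_{k+1}\le\Phi_k+e_k$ for $k=h-2$ and $k=h-1$. For small $\delta_0$, iteration gives $\Phi_h\le C(e^{-ch}\Phi_0+|\delta|)$. In the first case, $\Phi_0\le C$. In the second, $\Phi_h$ does not depend on $h$, so letting $h\to\infty$ gives $\Phi_0\le C|\delta|$. Finally, H\"older's inequality and $m\ge cY$ give
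\[
\E\big[(Q_x^{(h)})^{3/2}\big]\le\Phi_h^{3/4}\,\E[m(a_x)^{-3}]^{1/4}\le C\Phi_h^{3/4}.\qedhere
\]
\end{proof}

\subsection{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Lemma~\ref{l:resolvent}]
For every real $E$, the laws of $\Gamma_x(E+\iu\eta)$ are tight on $\overline\bbH$, by \eqref{e:weak}. By \eqref{e:rec} and the continuous mapping theorem, every limit point $\nu$ as $\eta\downarrow0$ satisfies $T_E\nu=\nu$. Along the same sequence, $R_{00}(E+\iu\eta)$ converges in law to $(V-E-\sum_{j=1}^db_j)^{-1}$, where the $b_j$ are independent with law $\nu$. Hence $E\in\cD$ if and only if some limit point gives positive mass to $\bbH$.

Let $E_0\in\cD$, and choose such a limit point. It satisfies $\nu(\cK_\theta)\ge\theta$ for some $\theta$, so Proposition~\ref{p:contraction} applies at $E_0$. Hyperbolic balls are compact. Markov's inequality therefore gives $\theta'>0$ such that $b_x^{(h)}(z)$ and $\Gamma_x(z)$ each lie in $\cK_{\theta'}$ with probability at least $1/2$, for all $h$ and all admissible $z$ with $|z-E_0|\le\delta_0$. For real $E$ with $|E-E_0|<\delta_0$, every limit point at $E$ then gives mass at least $1/2$ to $\cK_{\theta'}$. Thus $\cD$ is open.

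Now cover $I$ by finitely many such neighborhoods. We obtain one $\theta>0$ such that, for every $E\in I$, the laws of $(b_x^{(h)}(E))_{h\ge0}$ form a $\theta$-seeded family, and there is a fixed point $\nu$ of $T_E$ with $\nu(\cK_\theta)\ge\theta$. Part (2) follows from Proposition~\ref{p:tail} and the bound $Y(b)\le\Im b$.

For the remaining parts, construct the field $(a_x)$ at $E\in I$. Label the children of the root by $1,\dots,d$, and set $\widetilde R=(V_0-E-\sum_{j=1}^da_j)^{-1}$. By \eqref{e:convex} and \eqref{e:shift},
\[
Q\big(\widetilde R,R^{(L)}(z)\big)\le C(1+\kappa^2)\sum_{j=1}^dQ\big(a_j,b_j^{(L-1)}(z)\big)+C\kappa^2,\qquad\kappa=\frac{|z-E|}{\Im a_1}.
\]
The same bound holds with $R_{00}(z)$ and $\Gamma_j(z)$ in place of $R^{(L)}(z)$ and $b_j^{(L-1)}(z)$. Also $\Im\widetilde R\le1/\Im a_1$, and this variable has bounded moments of all orders. Combining \eqref{e:euclid}, Proposition~\ref{p:contraction}, and H\"older's inequality, we find
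\[
\E|\widetilde R-R^{(L)}(E)|\le Ce^{-cL},\qquad\E|\widetilde R-R_{00}(E+\iu\eta)|\le C\eta^{1/4},
\]
uniformly in $E\in I$ and $\eta\le\delta_0$. This proves part (1) and the convergence in part (3). Lastly,
\[
(\Im\widetilde R)^{-1}\le\Big|V_0-E-\sum_ja_j\Big|^2\Big/\Im a_1,
\]
and the right side has bounded expectation.
\end{proof}

\section{Analytic Continuation of the Truncated Resolvent}\label{s:continuation}

This section proves Lemma~\ref{l:amplitude}.

\subsection{A Deterministic Bound}

\begin{lemma}\label{l:disc}
Fix $E\in\R$, $L\ge1$, and $\eps>0$. Suppose that $\Im b_x^{(L-|x|)}(E)\ge\eps$ for all $x$ with $1\le|x|\le L$. Then $R^{(L)}$ is holomorphic on the disc $\{z\in\C:|z-E|\le\eps/(6L)\}$, and it is bounded there by $5/\eps$.
\end{lemma}

\begin{proof}
We show by induction on $h<L$ that, for $|x|=L-h$, the function $b_x^{(h)}$ maps the disc holomorphically into $\bbH$ and satisfies
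\[
\dist\big(b_x^{(h)}(z),b_x^{(h)}(E)\big)\le h/L.
\]
This is trivial for $h=0$. Suppose that it holds for $h$, and let $S(z)$ be the sum of $b_v^{(h)}(z)$ over the children $v$ of a vertex at depth $L-h-1$. By \eqref{e:convex}, we have $\dist(S(z),S(E))\le h/L\le1$. Hence $\Im S(z)\ge\eps/e$. Along the segment from $S(z)$ to $S(z)+z-E$, the imaginary part is at least $\eps/e-\eps/6\ge\eps/5$. So the segment has hyperbolic length at most $1/L$. The map $u\mapsto(V-E-u)^{-1}$ is a hyperbolic isometry, which completes the induction step. At the root, the same computation shows that the denominator of $R^{(L)}(z)$ has modulus at least $\eps/5$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Lemma~\ref{l:amplitude}]
Set $g(E)=\pi^{-1}\Im R^{(L)}(E)$, which is smooth on $\R$, and define
\[
\alpha^{(L)}(t)=\int f(E)g(E)e^{-\iu tE}\,dE.
\]
The measures $\pi^{-1}\Im R_{00}(E+\iu\eta)\,dE$ converge weakly to $\mu_0$ as $\eta\downarrow0$. By Fatou's lemma and Lemma~\ref{l:resolvent}(1),
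\begin{equation}\label{e:truncerror}
\E|\alpha_f(t)-\alpha^{(L)}(t)|\le Ce^{-cL}.
\end{equation}

Let $r=\eps/(12L)$. Choose a subset of $I$ with at most $C/r\le Ct$ points, such that every point of $I$ lies within distance $r$ of it. Let $\Omega$ be the event that the hypothesis of Lemma~\ref{l:disc} holds at each chosen point. A union bound gives
\begin{equation}\label{e:union}
\P(\Omega^c)\le CtK^Lp_I(\eps).
\end{equation}
On $\Omega$, Cauchy's estimates give $|g^{(k)}(E)|\le5\eps^{-1}k!\,r^{-k}$ for all $E\in I$ and $k\ge0$. By \eqref{e:gevrey} and the Leibniz rule,
\[
\|(fg)^{(L)}\|_\infty\le\frac{5C_f}\eps\Big(C_fL^s+\frac Lr\Big)^L\le\frac{5C_f}\eps\Big(\frac{24C_fL^{s+1}}\eps\Big)^L.
\]
Take $C_0=24eC_f$ and integrate by parts $L$ times. On $\Omega$, this yields $|\alpha^{(L)}(t)|\le C\eps^{-1}e^{-L}\le Cte^{-L}$. On $\Omega^c$, we use $|\alpha_f(t)|\le\|f\|_\infty$. Together with \eqref{e:truncerror} and \eqref{e:union}, these bounds prove \eqref{e:amplitude}.
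\end{proof}

\section{Trapping Configurations}\label{s:traps}

In this section, we prove Lemma~\ref{l:lower}. Let $E$ be a point at which $|f|$ is maximal. In the uniform case, we choose it in $[2-W/2,W/2-2]$. In both cases, $\rho$ is bounded below on $[E-2,E+2]$. Set
\[
\eta=\frac1{1000t},\qquad z=E+\iu\eta,\qquad\Sigma=\sum_{v\in\ch(0)}\Gamma_v(z).
\]

\subsection{Preliminary Reduction}

\begin{lemma}\label{l:reduction}
For all large $t$, we have $P_f(t)\ge c\,\eta\,\P(|\Sigma|\le1,\ \Im\Sigma\le\eta/2)$.
\end{lemma}

\begin{proof}
The variable $\Sigma$ is independent of $V_0$. On the event in the statement, we have $|V_0-E-\Re\Sigma|\le\eta/100$ with conditional probability at least $c\eta$. In that case, \eqref{e:rec} gives
\[
\int\frac{\eta^2}{(u-E)^2+\eta^2}\,\mu_0(du)=\eta\Im R_{00}(z)\ge0.66.
\]
Hence $\mu_0([E-10\eta,E+10\eta])\ge0.65$. For large $t$ and $u$ in this interval, $f(u)e^{-\iu tu}$ differs from $f(E)e^{-\iu tE}$ by at most $0.02\|f\|_\infty$. Therefore
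\[
|\alpha_f(t)|\ge(0.65\cdot0.98-0.35)\|f\|_\infty\ge\|f\|_\infty/4.\qedhere
\]
\end{proof}

We estimate $\Im\Sigma$ by iterating the identity $\Im\Gamma_x=|\Gamma_x|^2(\eta+\sum_{v\in\ch(x)}\Im\Gamma_v)$. Suppose that $|\Gamma_x(z)|^2\le q_j$ at each depth $j\in\{1,\dots,r\}$, and that $|\Gamma_x(z)|\le B_0$ at depth $r+1$. Then
\begin{equation}\label{e:barrier}
\Im\Sigma\le d\eta\sum_{j=1}^rK^{j-1}q_1\cdots q_j+dB_0K^rq_1\cdots q_r.
\end{equation}
The variables $\Gamma_x(z)$ at depth $r+1$ are independent of each other and of the potential at smaller depths.

\subsection{Conclusion}

\begin{proof}[Proof of Lemma~\ref{l:lower}]
Suppose first that $\rho$ is Gaussian. Set $B_0=1+4\|\rho\|_\infty$ and
\[
r=\big\lceil\sqrt{2\ln t/\ln K}\,\big\rceil+2.
\]
Let $B\ge2KB_0$ be a large constant, and consider the event that
\[
|V_x-E|\ge BK^{(r-|x|)/2}\quad\text{for }1\le|x|\le r,\qquad|\Gamma_x(z)|\le B_0\quad\text{for }|x|=r+1.
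\]
Each condition at depth $j\le r$ has probability at least $\exp(-CK^{r-j})$, and there are $dK^{j-1}$ of them. Each condition at depth $r+1$ has probability at least $1/2$, by \eqref{e:weak}. The event therefore has probability at least $\exp(-CrK^r)\ge\exp(-C\Psi(t))$.

On this event, induction from depth $r$ toward the root shows that we may take $q_j=4B^{-2}K^{j-r}$. If $B$ is large, then $|\Sigma|\le1$ and the first term in \eqref{e:barrier} is at most $\eta/4$. The second term is at most $dB_0K^{-r(r-1)/2}$. By the choice of $r$, this is $o(1/t)$, and so it is at most $\eta/4$ for large $t$. Lemma~\ref{l:reduction} now gives the claim, since $\ln t=o(\Psi(t))$.

Suppose next that $\rho$ is uniform. Set $B_0=1/(K+1)$ and $q=B_0^2$, and let $r$ be the least positive integer with $(Kq)^r\le\eta/14$. Then $K^r\le Ct^{\gamma_K}$. Consider the event that
\[
|V_x-E|\ge K+2\quad\text{for }1\le|x|\le r,\qquad|\Gamma_x(z)|\le B_0\quad\text{for }|x|=r+1.
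\]
Since $W>2K+4$, each condition has probability at least $c$. For those at depth $r+1$, this follows from \eqref{e:weak}. So the event has probability at least $\exp(-CK^r)$.

On this event, $|\Gamma_x(z)|\le B_0$ at all depths from $1$ to $r$, because $K+2-KB_0\ge K+1$. Thus $|\Sigma|\le1$, and \eqref{e:barrier} gives
\[
\Im\Sigma\le\frac{K+1}{K^2+K+1}\,\eta+\frac\eta{14}\le\frac\eta2.
\]
We conclude by Lemma~\ref{l:reduction}.
\end{proof}

\appendix
\section{Comparison with Random Regular Graphs}\label{s:rrg}

\begin{proof}[Proof of Lemma~\ref{l:rrg}]
We may assume that $N$ is large. Let $H_N$ be the operator on the random regular graph, let $o$ be the fixed vertex, and set $r=\lfloor\ln N/(4\ln K)\rfloor$. By \cite[Lemma 5.4]{LL26}, the ball of radius $r$ around $o$ contains a cycle with probability at most $CK^{2r}/N\le CN^{-1/2}$. On the complementary event, we identify this ball with the corresponding ball in $\bbT$ and use the same potential on both.

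Expand $\langle\delta_0,e^{-\iu uH}\delta_0\rangle$ in the Dyson series with respect to $A$. The term of order $k$ has modulus at most $(d|u|)^k/k!$, whatever the potential, and it involves only closed walks of length $k$. The same holds for $H_N$, and under the coupling the terms of order $k\le r$ agree. Hence
\[
\big|\langle\delta_0,e^{-\iu uH}\delta_0\rangle-\langle\delta_o,e^{-\iu uH_N}\delta_o\rangle\big|\le Ce^{-r}\qquad\text{for }|u|\le\frac r{e^2d}.
\]
Write $f(E)=\int\hat f(u)e^{-\iu uE}\,du$. By \eqref{e:gevrey} and integration by parts, $|\hat f(u)|\le C\exp(-c|u|^{1/s})$. For $0\le t\le r/(2e^2d)$, split the integral
\[
f(H)e^{-\iu tH}=\int\hat f(u)e^{-\iu(t+u)H}\,du
\]
at $|u|=r/(2e^2d)$, and do the same for $H_N$. This shows that the two return amplitudes differ by at most $C\exp(-cr^{1/s})$ when the ball is a tree. Both are always bounded by $\|f\|_\infty$, so the claim follows by taking expectations.
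\end{proof}

\end{document}
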